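\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem*{mainresult}{Main Result}
\numberwithin{equation}{section}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Tab}{Tab}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\fS}{\mathfrak S}
\newcommand{\mon}{\mathrm m}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
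\newcommand{\sv}{\mathsf v}
\newcommand{\st}{\mathsf t}

\begin{document}

\title[Stable bases of the Hilbert scheme]{Stable bases of the Hilbert scheme:\\ a tableau formula and Schur positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $K$-theoretic stable bases of the Hilbert scheme of points in the plane are symmetric functions $S^m_\lambda(X;q,t)$ depending on a slope $m$. They lead from transformed Schur functions at $m=0$ to modified Macdonald polynomials at $m=\infty$. For every partition and every positive slope, we express $S^m_\lambda$ as a positive sum over semistandard tableaux weighted by an inversion statistic. We then show that these tableaux describe a filtration on a standard module of the rational Cherednik algebra. This proves the conjecture of Gorsky and Negu\c{t} that the stable bases of positive slope are Schur positive, and realizes them as bigraded characters of standard modules.
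\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Since the work of Frobenius, the usual explanation for the Schur positivity of a symmetric function has been a representation of the symmetric group. For the modified Macdonald polynomials $\widetilde H_\lambda(X;q,t)$, Haiman supplied this explanation through the geometry of the Hilbert scheme of points in the plane; see \cite{Hai}. His work identifies the equivariant $K$-theory of this variety with symmetric functions, and the torus fixed points with the $\widetilde H_\lambda$.

A more recent source of symmetric functions is the theory of stable envelopes of Maulik and Okounkov \cite[\S9]{Ok}. For each irrational number $m$, called the \emph{slope}, it produces a basis $\{S^m_\lambda\}$. These bases are locally constant in $m$, so a rational slope gives two of them, one on each side. Near $m=0$ one obtains $s_\lambda[X/(1-q)]$, and adding $1$ to the slope amounts to applying the operator $\nabla$. Gorsky and Negu\c{t} \cite{GN} conjectured that $S^m_\lambda$ is Schur positive for all $m>0$. The reason they proposed is that it should be the bigraded character of a suitably filtered standard module of the rational Cherednik algebra.

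Several aspects of these bases are understood. Negu\c{t} \cite{Neg} proved a Pieri rule for them. Smirnov \cite{Sm} computed their restrictions to fixed points as symmetrized sums over trees, and Kononov and Smirnov \cite{KS} studied their dependence on the slope by means of mirror symmetry. These descriptions involve signs. On the side of representation theory, Gordon and Stafford \cite{GS} related filtered standard modules to sheaves on the Hilbert scheme, and unpublished work of Bezrukavnikov and Okounkov relates stable bases to standard modules in large characteristic.

The closest positive results concern particular combinations of stable basis elements. By \cite{Neg}, one alternating sum over hook shapes is the subject of the rational shuffle theorem \cite{Mel}. Ma \cite{Ma} identified it with the character of a filtered finite-dimensional module, and Boixeda Alvarez, Hameister and Ma \cite{BHM} have extended this picture to modules of minimal support. For integer slopes there is the formula for powers of $\nabla$ due to Carlsson and Mellit \cite{CM}. We treat each individual basis element, at every positive slope.

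\begin{mainresult}
For every partition $\lambda$ and every irrational $m>0$,
\[
S^m_\lambda(X;q,t)=\sum_{T\in\Tab(\lambda)}q^{|T|}(qt)^{\iota_m(\lambda)-\inv_m(T)}x^T,
\]
in the notation of Section~\ref{sec:defs}. This series is the bigraded character of a filtered standard module. Both $S^m_\lambda$ and $(1-q)S^m_\lambda$ are Schur positive.
\end{mainresult}

To prove the formula we adapt the method by which Ayyer, Mandelshtam and Martin \cite{AMM} established their queue inversion formula for $\widetilde H_\lambda$, and which originates with Haglund, Haiman and Loehr \cite{HHL}. One shows that a sum over fillings is symmetric using LLT polynomials. One then checks two triangularity axioms by cancellation among fillings in a signed alphabet. We show that stable bases are determined by a deformation of these axioms, in which vanishing is replaced by a bound on degrees.

Section~\ref{sec:main} states the results, and Section~\ref{sec:background} derives the deformed axioms. Section~\ref{sec:sym} proves symmetry. The cancellation takes place in Section~\ref{sec:cancel} and is applied to both axioms in Section~\ref{sec:axioms}. Section~\ref{sec:filt} constructs the filtration, and Section~\ref{sec:conclusion} assembles the proofs.

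\section{Main result and related work}\label{sec:main}

\subsection{Definitions and main result}\label{sec:defs}

Fix a partition $\lambda$ of $n$ and an irrational number $m>0$. We draw $\lambda$ in French notation, with rows of lengths $\lambda_1,\lambda_2,\dots$. The \emph{content} $c(u)$ of a cell is its column index minus its row index, and $c_\lambda=\sum_{u\in\lambda}c(u)$.

Order $\mathbb A=\Z\times\Z_{>0}$ lexicographically. For $(\pi,a)\in\mathbb A$ we call $\pi$ the \emph{level} and $a$ the \emph{letter}, and we put $(\pi,a)+k=(\pi+k,a)$ for $k\in\Z$. A \emph{filling} assigns an entry $T(u)=(\pi(u),a(u))\in\mathbb A$ to each cell. We write
\[
|T|=\sum_u\pi(u),\qquad x^T=\prod_u x_{a(u)}.
\]
A \emph{tableau} is a filling with nonnegative levels that increases weakly along rows and strictly up columns. The set of tableaux is $\Tab(\lambda)$.

\begin{defn}
A triple $(u,v,k)$, consisting of two distinct cells and an integer, is \emph{attacking} if
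\[
0<k+m\,(c(u)-c(v))<m.
\]
It is an \emph{inversion} of $T$ if in addition $T(u)\ge T(v)+k$. A pair $(u,k)$ is a \emph{degenerate inversion} of $T$ if $1\le k\le\pi(u)$ and $k+m\,c(u)<0$. Let $\inv_m(T)$ be the number of inversions of both kinds, and let $\iota_m(\lambda)$ be the number of attacking triples with $k<0$.
\end{defn}

Throughout the paper we put $L=qt$ and regard $q$ and $L$ as the independent variables. Define
\[
C^m_\lambda(X;q,t)=\sum_{T\in\Tab(\lambda)}q^{|T|}L^{\iota_m(\lambda)-\inv_m(T)}x^T .
\]
No attacking triple has $k=0$. Hence $\inv_m(T)=\iota_m(\lambda)$ when $|T|=0$, and the constant term of this power series in $q$ is $s_\lambda$.

\begin{theorem}\label{thm:formula}
The expansion of $S^m_\lambda$ at $q=0$ is $C^m_\lambda$.
\end{theorem}

\noindent\emph{Proof sketch.} Proposition~\ref{prop:free} removes the tableau conditions at the cost of a linear combination of $2^n$ sums. After either of the substitutions in \eqref{A1} and \eqref{A2}, these sums break into pieces controlled by Theorem~\ref{thm:cancel}. Proposition~\ref{prop:axioms} then identifies $C^m_\lambda$.

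\begin{example}
Let $\lambda=(2,1)$ and $1/3<m<1/2$. The only attacking triple is $(u,v,1)$, where $c(u)=-1$ and $c(v)=1$, and there are no degenerate inversions. Tableaux with $T(u)\ge T(v)+1$ become one-row tableaux when $T(u)$ is lowered by one level. Therefore
\[
S^m_{21}=s_{21}[X/(1-q)]+(t^{-1}-q)\,s_3[X/(1-q)].
\]
\end{example}

\begin{remark}
The levels of a tableau form a reverse plane partition. Such objects index fixed quasimaps to the Hilbert scheme, and their appearance here is suggested by the relation between stable envelopes and limits of vertex functions in \cite{DS}. Tableaux of this kind also index Griffeth's basis of the standard modules \cite{Gr}.
\end{remark}

\subsection{Rational Cherednik algebras}\label{sec:cher}

Let $\mathsf H$ be the algebra over $R=\C[\kappa,\hbar]$ generated by $\fS_n$, commuting elements $\sx_1,\dots,\sx_n$ and commuting elements $\sy_1,\dots,\sy_n$. The group permutes both families, and
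\[
[\sy_i,\sx_j]=-\kappa\,(i\,j)\quad(i\ne j),\qquad [\sy_i,\sx_i]=\hbar+\kappa\sum_{j\ne i}(i\,j).
\]
Let $V_\lambda$ be the irreducible $\fS_n$-module, with all $\sy_i$ acting by zero. It induces the $\mathsf H$-module $\mathsf M=R[\sx]\otimes V_\lambda$. Setting $\hbar=1$ and $\kappa=-\gamma$ gives the rational Cherednik algebra $H_\gamma$ and its \emph{standard module} $M_\gamma(\lambda)$. The kernel $\overline M_\gamma(\lambda)$ of $\sy_1+\dots+\sy_n$ is the standard module of the Cherednik algebra of the reflection representation.

Filter $H_\gamma$ by placing $\fS_n$ and the $\sx_i$ in degree $0$ and the $\sy_i$ in degree $1$. We consider filtrations of $M=M_\gamma(\lambda)$ that respect the decomposition $M=\bigoplus_N M_N$ by degree in $\sx$. The \emph{character} of such a filtration is $\sum_{N,j}q^NL^j\operatorname{Frob}(\operatorname{gr}_jM_N)$.

\begin{theorem}\label{thm:filtration}
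Let $\gamma\in\C$ be any number other than a rational number in $[-m,0]$; in particular, $\gamma$ may be any positive number. Then $M_\gamma(\lambda)$ has a good filtration with character $S^m_\lambda$. The induced filtration on $\overline M_\gamma(\lambda)$ has character $(1-q)S^m_\lambda$.
\end{theorem}

\begin{corollary}\label{cor:pos}
The Schur coefficients of $(1-q)S^m_\lambda$, and hence those of $S^m_\lambda$, lie in $\Z_{\ge0}[L^{\pm1}][[q]]$.
\end{corollary}

The picture proposed in \cite{GN} also involves simple modules, and compatibility with morphisms, induction and restriction. We do not prove those statements.

\section{Background and preliminaries}\label{sec:background}

\subsection{The axioms characterizing $S^m_\lambda$}

For a rational function $b$ of $q$ over $\Q(L)$, let $\ord b$ be its order of vanishing at $0$ and $\deg b$ the order of its pole at $\infty$. Partitions are compared in dominance order; recall that $\mu>\lambda$ implies $c_\mu>c_\lambda$. With arms measured along rows, put
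\[
A_\mu=\widetilde H_\mu\Big/\prod_{u\in\mu}\bigl(t^{\mathrm{leg}(u)}-q^{\mathrm{arm}(u)+1}\bigr).
\]
The stable basis element $S^m_\lambda$ is defined by three conditions:
\begin{itemize}
\item[(S1)] $S^m_\lambda[(1-q)X]$ has Schur coefficients in $\Z[q^{\pm1},t^{\pm1}]$;
\item[(S2)] $S^m_\lambda=\sum_{\mu\ge\lambda}b_\mu A_\mu$ with $b_\lambda=1$;
\item[(S3)] $\deg b_\mu\le m(c_\mu-c_\lambda)\le\ord b_\mu$ whenever $b_\mu\neq0$.
\end{itemize}
These are the axioms of \cite[\S9]{Ok} under Haiman's identification. Condition (S1) says that the class is integral and supported on the full attracting set. The coefficient $b_\mu$ is the ratio of the restrictions of $S^m_\lambda$ and $S^m_\mu$ to the fixed point $\mu$, so (S3) is the usual inclusion of Newton intervals. We normalize the slope as in \cite{Neg,GN}, so that slope $0$ gives transformed Schur functions. To pass to the notation of \cite{GN}, transpose all partitions and put $(q_1,q_2)=(t,q)$.

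We write $\mon_\mu$ for the monomial symmetric functions. The definition of $\widetilde H_\mu$ from the integral form $J_\mu$, together with the symmetry $\widetilde H_\mu(q,t)=\widetilde H_{\mu'}(t,q)$, gives
\begin{equation}\label{eq:PQ}
A_\mu[(q-1)X]=(-1)^nP_{\mu'}(X;t,q^{-1}),\qquad A_\mu[(1-t^{-1})X]=Q_\mu(X;q,t^{-1}),
\end{equation}
with $P$ and $Q$ as in \cite[Chapter VI]{Mac}.

Conditions (S1)--(S3) have at most one solution. Indeed, in the difference of two solutions take $\mu$ minimal with $b_\mu\ne0$, so that $\mu>\lambda$. By (S1) and \eqref{eq:PQ}, $b_\mu$ is a Laurent polynomial, and hence $\ord b_\mu\le\deg b_\mu$. This contradicts (S3), because $m(c_\mu-c_\lambda)$ is irrational.

\begin{proposition}\label{prop:axioms}
Let $C$ be a symmetric function of degree $n$ over $\Z[L^{\pm1}][[q]]$ with constant term $s_\lambda$. Suppose that
\begin{align}
q^N\mon_{\mu'}\text{ occurs in }C[(q-1)X]&\ \Longrightarrow\ \mu\ge\lambda\text{ and }N\le m(c_\mu-c_\lambda),\label{A1}\\
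q^N\mon_{\mu}\text{ occurs in }C[(1-t^{-1})X]&\ \Longrightarrow\ N\ge m(c_\mu-c_\lambda).\label{A2}
\end{align}
Then $C$ is the expansion of $S^m_\lambda$ at $q=0$.
\end{proposition}

\begin{proof}
By \eqref{A1}, $C[(q-1)X]$ is a polynomial in $q$. So $C$ is rational and satisfies (S1). Write $C=\sum b_\mu A_\mu$.

The coefficients of $J_\mu$ are polynomials in its two parameters, and $t=L/q$. Hence the unitriangular matrix expressing the $P_{\mu'}(X;t,q^{-1})$ in monomials is regular at $q=\infty$, and so is its inverse. By \eqref{eq:PQ}, $b_\mu$ is therefore a combination of the coefficients of $\mon_{\nu'}$ in $C[(q-1)X]$ for $\nu\le\mu$, with multipliers regular at $\infty$. Now \eqref{A1} gives the triangularity in (S2) and the first inequality in (S3). It also shows that the coefficient of $\mon_{\lambda'}$ equals its constant term $(-1)^n$, so $b_\lambda=1$.

Likewise, the triangular matrix expressing the $Q_\mu(X;q,t^{-1})$ in monomials is regular and invertible at $q=0$. So $b_\mu$ is a combination of the coefficients of $\mon_\nu$ in $C[(1-t^{-1})X]$ for $\nu\ge\mu$, with multipliers regular at $0$. The second inequality in (S3) follows from \eqref{A2}.
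\end{proof}

\subsection{LLT polynomials}

Call a finite real sequence $\xi$ \emph{generic} if $\xi_i\ne0$ for all $i$ and $\xi_j-\xi_i\notin\{0,\pm m\}$ for $i\ne j$. Write $i\to j$ when $0<\xi_j-\xi_i<m$, and put
\[
G_\xi[X]=\sum_{a_1,a_2,\ldots\ge1}L^{\#\{(i,j)\,:\,i\to j,\ a_i>a_j\}}\prod_ix_{a_i}.
\]
This is the LLT polynomial of a tuple of single cells with contents $\lfloor\xi_i/m\rfloor$, ordered by the fractional parts of the $\xi_i/m$. It is therefore symmetric \cite{LLT,HHL}. Reversing the alphabet shows that $G_{-\xi}=G_\xi$.

We write $[h]=(1-L^h)/(1-L)$ for $h\in\Z$, and $\chi(\cdot)$ for the indicator of a condition.

\section{Proof of Theorem~\ref{thm:formula}: symmetry}\label{sec:sym}

\begin{theorem}\label{thm:sym}
The series $C^m_\lambda$ is symmetric in the variables $x_i$.
\end{theorem}

Number the cells $1,\dots,n$ row by row, from bottom to top and from left to right. We write $c_i$ and $T_i=(\pi_i,a_i)$ for the content and entry of cell $i$, and $\mathbf c=\mathbf c(\lambda)=(c_1,\dots,c_n)$. For $\theta\in\R^n$ and any filling $T$, define
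\begin{equation}\label{eq:d}
\begin{split}
d_\theta(T)={}&\#\{(i,k):k+\theta_i<0,\ \pi_i<k\}\\
&-\#\{(i,j,k):0<k+\theta_i-\theta_j<m,\ T_i\ge T_j+k\},
\end{split}
\end{equation}
where $k$ runs over $\Z$. On $\Tab(\lambda)$, the function $d_{m\mathbf c}+\inv_m$ is constant.

Choose sufficiently small numbers $0<\delta_1<\dots<\delta_n$. For $\varepsilon\in\{\pm1\}^n$ put $\theta^\varepsilon_i=mc_i+\varepsilon_i\delta_i$. Then $\rho+\theta^\varepsilon$ is generic for all $\rho\in\Z^n$. Call two fillings \emph{equivalent} if they have the same multiset of entries on each diagonal. An equivalence class contains at most one tableau, obtained by sorting the diagonals.

\begin{proposition}\label{prop:free}
There are $k_\varepsilon\in\Q(L)$ such that, for every equivalence class $\mathcal E$,
\[
\sum_{T\in\mathcal E\cap\Tab(\lambda)}L^{\iota_m(\lambda)-\inv_m(T)}=\sum_\varepsilon k_\varepsilon\sum_{T\in\mathcal E}L^{d_{\theta^\varepsilon}(T)}.
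\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
Once the levels $\pi$ are fixed, the condition $T_i\ge T_j+k$ depends on the letters only when $k=\pi_i-\pi_j$. So the sum of $L^{d_{\theta^\varepsilon}(T)}x^T$ over fillings with levels $\pi$ is a power of $L$ times $G_{\pi+\theta^\varepsilon}$. By Proposition~\ref{prop:free}, each coefficient of $C^m_\lambda$ is a finite linear combination of these symmetric functions.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:free}]
Since $m$ is irrational, passing from $m\mathbf c$ to $\theta^\varepsilon$ affects only terms of \eqref{eq:d} with $k=0$. For $i<j$, the sign of $\varepsilon_j\delta_j-\varepsilon_i\delta_i$ is $\varepsilon_j$. Hence $d_{\theta^\varepsilon}=d_{m\mathbf c}+\sum_jd_j^{\varepsilon_j}$, where
\begin{align*}
d_j^+&=-\#\{i<j:c_i=c_j,\ T_i\le T_j\}-\#\{i<j:c_i=c_j+1,\ T_i\ge T_j\},\\
d_j^-&=\chi(c_j=0,\ \pi_j<0)-\#\{i<j:c_i=c_j-1,\ T_i\le T_j\}\\
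&\qquad-\#\{i<j:c_i=c_j,\ T_i\ge T_j\}.
\end{align*}
Up to an additive constant, $d_j^+-d_j^-$ equals
\[
h_j=\psi_j(T_j)-\#\{i<j:c_i=c_j,\ T_i\le T_j\}-\#\{i<j:c_i=c_j,\ T_i<T_j\},
\]
where, for $b\in\mathbb A$,
\begin{align*}
\psi_j(b)={}&\chi(c_j=0,\ b\text{ has level}\ge0)+\#\{i<j:c_i=c_j-1,\ T_i\le b\}\\
&+\#\{i<j:c_i=c_j+1,\ T_i<b\}.
\end{align*}
Thus $L^{d_j^-}[h_j]$ is a fixed linear combination of $L^{d_j^-}$ and $L^{d_j^+}$. The function $d_{m\mathbf c}$ is constant on $\mathcal E$. It therefore suffices to show that
\[
\Sigma(\mathcal E)=\sum_{T\in\mathcal E}\prod_{j=1}^nL^{d_j^-(T)}[h_j(T)]
\]
is a power of $L$ depending only on $\lambda$ if $\mathcal E$ contains a tableau, and is zero otherwise.

We use induction on $n$. Let $B$ be the multiset of entries on the diagonal of cell $n$, and let $|B|=r+1$. Group the terms by the value $b=T_n\in B$, which determines $d_n^-$ and $h_n$. By induction, $b$ contributes only if the remaining entries sort into a tableau on the cells $1,\dots,n-1$. In that case we call $b$ \emph{removable}, and it contributes a fixed power of $L$ times $L^{d_n^-}[h_n]$. If no value is removable, then $\Sigma(\mathcal E)=0$ and $\mathcal E$ contains no tableau.

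Suppose that $b$ is removable, leaving $b_1<\dots<b_r$. The function $\psi=\psi_n$ depends only on $\mathcal E$, and takes values from $0$ to $2r+1$. An entry in the $i$th cell of this diagonal satisfies the tableau conditions exactly when the three summands of $\psi$ take prescribed values, whose sum is $2i-1$. For $i\le r$ these values are attained at $b_i$, and for $i=r+1$ they are the maximal values. All three summands are weakly increasing. So an entry $b'$ fits in the $i$th cell if and only if $\psi(b')=2i-1$. There are four cases.
\begin{enumerate}
\item If $\psi(b)=2r+1$, then $\mathcal E$ contains a tableau and only $b$ is removable. We have $h_n=1$, and $-d_n^-$ is the number of cells of content $c_n-1$.
\item If $\psi(b)=2i$, then only $b$ is removable, and $h_n=2i-i-i=0$.
\item If $b=b_i$, then only this value is removable, and $h_n=(2i-1)-i-(i-1)=0$.
\item If $\psi(b)=2i-1$ with $i\le r$ and $b\ne b_i$, then exactly $b$ and $b_i$ are removable. The larger has $h_n=-1$ and the smaller has $h_n=1$. The value of $d_n^-$ is one less for the smaller. The contributions cancel because $[-1]+L^{-1}[1]=0$.
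\end{enumerate}
In the last three cases $\mathcal E$ contains no tableau. This completes the induction.
\end{proof}

\section{A cancellation theorem for super fillings}\label{sec:cancel}

For generic $\xi\in\R^n$ and two alphabets $X',X''$, define
\[
U_\xi[X',X'']=\sum_{J\subseteq\{1,\dots,n\}}L^{\#\{j\in J\,:\,\xi_j<0\}+\#\{(i,j)\,:\,i\to j,\ i\notin J,\ j\in J\}}\,G_{\xi|_J}[X'']\,G_{\xi|_{J^c}}[X'].
\]
Taking $X'=-X$ and $X''=X$ gives a signed sum over super fillings, as in \cite{HHL,AMM}. Write $\xi\preceq\xi'$ if $\xi$ is entrywise at most $\xi'$ after both have been sorted.

\begin{theorem}\label{thm:cancel}
If $\mon_{\mu'}$ occurs in $U_\xi[-X,X]$, then $\xi\preceq m\,\mathbf c(\mu)$.
\end{theorem}

We organize the cancellation by conjugating with $L$-exponentials, an operation familiar from quantum cluster mutation \cite{FG}. Assume that $\xi_1<\dots<\xi_n$. Consider power series over $\Q(L)$ in central variables $x_a$ and variables $w_0,w_1,\dots,w_n$ satisfying
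\[
w_jw_i=Lw_iw_j\ \text{ if }i\to j,\qquad w_jw_0=Lw_0w_j\ \text{ if }\xi_j<0,
\]
with all other pairs commuting. Put $w^{\mathbf e}=w_1^{e_1}\cdots w_n^{e_n}$ and
\[
\Phi(z)=\sum_{e\ge0}\frac{z^e}{[e]!},\qquad E(x)=\Phi(xw_1)\cdots\Phi(xw_n).
\]
The $L$-multinomial coefficients count inversions of words. So the coefficient of $w^{\mathbf e}$ in $E[X]=E(x_1)E(x_2)\cdots$ is $G_{\xi'}[X]/\prod_i[e_i]!$, where $\xi'$ is obtained by replacing each $\xi_i$ with $e_i$ distinct nearby points. It follows that the $E(x_a)$ commute and that $E[-X]=E[X]^{-1}$. Define
\[
\tau_k=E(x_k)\cdots E(x_1)\,w_0\,E(x_1)^{-1}\cdots E(x_k)^{-1}.
\]
This is symmetric in $x_1,\dots,x_k$, and its coefficient of $w_0w_1\cdots w_n$ is $U_\xi[-X,X]$ in $k$ variables. In each term $w_0w^{\mathbf e}$, the total degree in $x$ is $e_1+\dots+e_n$.

\begin{lemma}\label{lem:window}
Suppose that $w_0w^{\mathbf e}$ occurs in $\tau_k$, with $k\ge1$. Then some $w_0w^{\mathbf e'}$ occurs in $\tau_{k-1}$ such that, for every $i$,
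\begin{equation}\label{eq:window}
e_i+\sum_{h:\,i\to h}e_h\ \le\ \chi(\xi_i<0)+e'_i+\sum_{h:\,h\to i}e'_h .
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:count}
If $w_0w^{\mathbf e}$ occurs in $\tau_k$ and $j\in\Z$, then
\[
\sum_{i:\,\xi_i>jm}e_i\le\sum_{a=1}^k\max(a-1-j,0).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:window}]
We have $\Phi(Lz)=(1+(L-1)z)\Phi(z)$. So $\Phi(L^gz)/\Phi(z)$ is a rational function of degree $g$ for every $g\in\Z$, and is a polynomial for $g\ge0$. Conjugation by $\Phi(xw_i)$ multiplies $w_0w^{\mathbf e}$ on the right by $\Phi(L^{g}xw_i)/\Phi(xw_i)$, where
\[
g=g_i(\mathbf e)=\chi(\xi_i<0)+\sum_{h:\,h\to i}e_h-\sum_{h:\,i\to h}e_h .
\]
This operation and its inverse change only the exponent of $w_i$.

We first show that $\tau_k$ is a polynomial. To compute $\tau_1$, conjugate $w_0$ by $\Phi(x_1w_i)$ for $i=n,\dots,1$ in turn. Inductively, each monomial present before step $i$ is squarefree, and involves only indices $h>i$ whose positions $\xi_h$ are negative and more than $m$ apart. Thus $g_i\in\{0,1\}$, and $g_i=1$ exactly when $i$ can be adjoined with these properties preserved. Hence $\tau_1$ has degree at most $n$ in $x_1$. The same is then true of $\tau_k$, and by symmetry $\tau_k$ has degree at most $n$ in every $x_a$. So it is a polynomial.

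Now let $f_{n+1}=\tau_{k-1}$ and $f_i=\Phi(x_kw_i)f_{i+1}\Phi(x_kw_i)^{-1}$, so that $f_1=\tau_k$. The exponents of $w_1,\dots,w_{i-1}$ in $f_i$ are bounded, by comparison with $f_{n+1}$. Those of $w_i,\dots,w_n$ are bounded, by comparison with $f_1$. So each $f_i$ is a polynomial.

Fix all exponents other than that of $w_i$. The corresponding parts of $f_i$ and $f_{i+1}$ are polynomials in $w_i$, related by a rational factor of degree $g_i$. Consequently, if an exponent vector occurs in $f_i$, we can change its $i$th entry from $e_i$ to some $e_i'\ge e_i-g_i$ and obtain a vector that occurs in $f_{i+1}$. Starting from $\mathbf e$, do this for $i=1,\dots,n$. At step $i$ precisely the entries with $h<i$ have already been changed, and so we obtain \eqref{eq:window}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Let $i_1$ be the first index with $\xi_{i_1}>jm$, and let $i_{r+1}$ be the first index with $\xi_{i_{r+1}}>\xi_{i_r}+m$, for as long as these exist. The intervals $[\xi_{i_r},\xi_{i_r}+m)$ cover each point $\xi_i>jm$ exactly once. The intervals $(\xi_{i_r}-m,\xi_{i_r}]$ are disjoint and lie above $(j-1)m$. At most $\max(-j,0)$ of the $\xi_{i_r}$ are negative. Summing \eqref{eq:window} over the $i_r$ gives
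\[
\sum_{\xi_i>jm}e_i\le\max(-j,0)+\sum_{\xi_i>(j-1)m}e_i'.
\]
The lemma follows by induction from $\tau_0=w_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cancel}]
Put $\nu=\mu'$, padded with zeros to length $n$. Then $x^\nu w_0w_1\cdots w_n$ occurs in $\tau_n$. For $0\le k\le n$, the element $\tau_n$ is a conjugate of $\tau_k$ by a series not involving $x_1,\dots,x_k$. So $\tau_k$ contains a term $w_0w^{\mathbf e}$ with all $e_i\le1$ and $\sum e_i=\nu_1+\dots+\nu_k$. By Lemma~\ref{lem:count},
\[
\#\{i:\xi_i>jm\}\le\sum_{a\le k}\max(a-1-j,0)+\sum_{a>k}\nu_a .
\]
The terms of the first sum increase weakly with $a$, and those of the second decrease weakly. For the best choice of $k$ the right side is therefore $\sum_a\min(\nu_a,\max(a-1-j,0))$. This is the number of cells of $\mu$ with content greater than $j$, counted by columns. Since $j\in\Z$ is arbitrary, $\xi\preceq m\,\mathbf c(\mu)$.
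\end{proof}

\section{Proof that $C^m_\lambda$ satisfies \eqref{A1} and \eqref{A2}}\label{sec:axioms}

\begin{theorem}\label{thm:A}
The series $C^m_\lambda$ satisfies \eqref{A1} and \eqref{A2}.
\end{theorem}

\begin{lemma}\label{lem:shift}
The coefficient of $q^N$ in $C^m_\lambda[X'+qX'']$ is a $\Q(L)$-linear combination of the functions $U_{\rho+\theta^\varepsilon}[X',X'']$ with $\rho\in\Z_{\ge0}^n$ and $\sum\rho_i=N$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:sym} we may use the letters of $X'$ followed by the letters of $X''$. Given a filling, let $J$ be the set of cells with letters in $X''$, and put $\rho_i=\pi_i+\chi(i\in J)$. The exponent of $q$ is $\sum\rho_i$. The conditions $\rho\in\Z_{\ge0}^n$ and $\sum\rho_i=N$ depend only on the equivalence class. By Proposition~\ref{prop:free}, it is enough to sum $L^{d_\theta(T)}x^T$ over all fillings with a fixed $\rho$, where $\theta=\theta^\varepsilon$.

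Put $\xi=\rho+\theta$. The first term of \eqref{eq:d} is a constant plus $\#\{j\in J:\xi_j<0\}$. In terms of the pairs $(\rho_i,a_i)$, the order on entries is again lexicographic, but now the letters of $X''$ come before those of $X'$. With this new order on letters, the second term of \eqref{eq:d}, including its sign, is a constant plus $\#\{(i,j):i\to j,\ a_i>a_j\}$. So the sum is a power of $L$ times $U_\xi[X',X'']$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take $X'=-X$ and $X''=X$, and suppose that $q^N\mon_{\mu'}$ occurs. By Lemma~\ref{lem:shift} and Theorem~\ref{thm:cancel}, some $\rho+\theta^\varepsilon\preceq m\,\mathbf c(\mu)$ with $\rho\in\Z_{\ge0}^n$ and $\sum\rho_i=N$. The $\delta_i$ may be taken arbitrarily small. Hence $N+mc_\lambda\le mc_\mu$ and $\mathbf c(\lambda)\preceq\mathbf c(\mu)$.

The number of cells of $\lambda$ with content greater than $j$ is
\[
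\sum_{i=1}^n\bigl(\max(\lambda_i-i-j,0)-\max(-i-j,0)\bigr).
\]
So $\sum_i\max(\lambda_i-i-j,0)\le\sum_i\max(\mu_i-i-j,0)$ for all $j\in\Z$. This is the usual criterion for $(\mu_i-i)$ to majorize $(\lambda_i-i)$. Thus $\mu\ge\lambda$, which proves \eqref{A1}.

For \eqref{A2}, take $X'=X$ and $X''=-L^{-1}X$. Replacing $J$ by its complement and using $G_{-\xi}=G_\xi$, we find
\[
U_\xi[X,-L^{-1}X]=L^{-\#\{i\,:\,\xi_i>0\}}\,U_{-\xi}[-X,X].
\]
If $q^N\mon_\mu$ occurs, then Theorem~\ref{thm:cancel} gives $-\rho-\theta^\varepsilon\preceq m\,\mathbf c(\mu')$ for some $\rho$ and $\varepsilon$ as above. Summing the entries gives $-N-mc_\lambda\le-mc_\mu$.
\end{proof}

\section{From tableaux to a filtration}\label{sec:filt}

Give $\sx_i$ weight $q$, give $\sy_i$ weight $t$, and give $\kappa,\hbar$ weight $L$. An element of weight $q^NL^j$ is said to have \emph{degree} $N$. Fix $\gamma$ as in Theorem~\ref{thm:filtration}, and put $\mathsf M_\gamma=\mathsf M/(\kappa+\gamma\hbar)\mathsf M$.

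\begin{theorem}\label{thm:lattice}
There is a bigraded submodule $\mathsf N_\gamma\subseteq\mathsf M_\gamma$ such that
\begin{enumerate}
\item $\hbar^a\mathsf M_\gamma\subseteq\mathsf N_\gamma$ for some $a$;
\item the Frobenius series of $\mathsf N_\gamma/\hbar\mathsf N_\gamma$ is a power of $L$ times $C^m_\lambda$;
\item $(\sy_1+\dots+\sy_n)\mathsf N_\gamma\subseteq\hbar\mathsf N_\gamma$.
\end{enumerate}
\end{theorem}

The operators below are those of Webster's extended Coulomb branch category \cite{W1,W2}, with the slope allowed to vary. We describe them by divisibility conditions, in the manner of \cite{GKV}, and prove the facts that we need.

\subsection{Operators attached to galleries}

Let $W=\fS_n\ltimes\Z^n$ act on points $(\theta,\zeta)\in\R^n\times\R_{>0}$ by permuting and translating $\theta$. A \emph{root} is a function $\alpha=\theta_i-\theta_j+k$ with $i\ne j$ and $k\in\Z$. Its reflection is $r_\alpha$. A \emph{barrier} is a function of the form $\zeta-\alpha$ or $\theta_i+k$. The zero sets of roots and barriers form a locally finite $W$-stable arrangement. We denote a chamber by any of its points.

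Let $\cP=R[z_1,\dots,z_n]$. For an affine function $\beta$, let $\bar\beta\in\cP$ be obtained by replacing $\theta_i,\zeta,1$ with $z_i,\kappa,\hbar$. Let $W$ act on $\cP$ so that this map is equivariant. Let $\cP'$ be obtained from $\cP$ by inverting $\bar\alpha$ for all roots $\alpha$. We grade $\cP'\rtimes W$ by giving $z_i$ weight $L$, and giving $g\in W$ weight $q^N$ if $g$ increases $\sum\theta_i$ by $N$.

The nil-Hecke algebra $\mathcal N\subseteq\cP'\rtimes W$ is generated by $\cP$, $W$ and the elements $\partial_\alpha=\bar\alpha^{-1}(1-r_\alpha)$. For chambers $p,p'$, put
\[
\phi(p',p)=\prod_{\substack{\beta\text{ a barrier}\\ \beta(p)<0<\beta(p')}}\bar\beta,\qquad
\cB(p',p)=\Bigl\{\sum_gf_g\,g\in\mathcal N:\ f_g\in\phi(p',gp)\cP'\text{ for all }g\Bigr\}.
\]
Since $\phi(p'',p)$ divides $\phi(p'',p')\phi(p',p)$, we have $\cB(p'',p')\cB(p',p)\subseteq\cB(p'',p)$. Also $\phi(p',p)\in\cB(p',p)$ and $g\in\cB(gp,p)$.

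To a step from $p$ to an adjacent chamber $p'$, attach $\phi(p',p)$ if it crosses a barrier, and $\partial_\alpha$ if it crosses a root $\alpha$. In the second case $p'=r_\alpha p$, so both operators lie in $\cB(p',p)$. To a gallery, attach the product of the operators of its steps, with the first step on the right. Now fix $p$ and $p'$. For each $g\in W$ choose a minimal gallery from $p$ to $g^{-1}p'$, and let $D_g\in\cB(p',p)$ be $g$ times its operator.

\begin{lemma}\label{lem:basis}
For any choice of galleries, the $D_g$ form a basis of $\cB(p',p)$ as a left and as a right $\cP$-module.
\end{lemma}

\begin{proof}
Let $\ell(g)$ be the number of root hyperplanes between $gp$ and $p'$, and let $\Delta_g$ be the product of the corresponding $\bar\alpha$. Move $p$ and $p'$ into the fundamental alcove by elements of $W$. If the barrier factors are omitted, the $D_g$ then become, up to sign, the standard $\cP$-basis of $\mathcal N$ given by reduced products of divided differences \cite{KK}. That basis has leading terms $\pm\Delta_g^{-1}g$, all other terms having smaller $\ell$. A minimal gallery crosses no hyperplane twice, so with the barrier factors included,
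\begin{equation}\label{eq:lead}
D_g=\pm\phi(p',gp)\,\Delta_g^{-1}g+(\text{terms with smaller }\ell).
\end{equation}
This proves independence. Given an element of $\cB(p',p)$, take $g$ in its support with $\ell(g)$ maximal. Its coefficient is $f/\Delta_g$ with $f\in\cP$. Barriers are coprime to roots, so $\phi(p',gp)$ divides $f$ in $\cP$. We can therefore remove this term by subtracting a left or right multiple of $D_g$, and continue by induction.
\end{proof}

Let $o$ be the chamber with $\theta_i=-i/(n+1)$ and $0<\zeta<1/(n+1)$. Write $r_i,\partial_i$ for the operators of the root $\theta_i-\theta_{i+1}$. Define $\varpi\in W$ by $\varpi^{-1}\theta=(\theta_2,\dots,\theta_n,\theta_1-1)$, and write $\sigma_i=(i\ i{+}1)\in\mathsf H$. The polynomial representation of the trigonometric Cherednik algebra restricts to an injective homomorphism $\mathsf H\to\cP'\rtimes W$ \cite{Ch,Su,W2}, given by
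\begin{equation}\label{eq:embed}
\sigma_i\mapsto r_i-\kappa\partial_i,\qquad \sx_1\sigma_1\cdots\sigma_{n-1}\mapsto\varpi,\qquad \sigma_{n-1}\cdots\sigma_1\sy_1\mapsto\varpi^{-1}z_1 .
\end{equation}
It preserves weights and sends $\sx_i\sy_i+\kappa\sum_{j<i}(j\,i)$ to $z_i$.

\begin{lemma}
The image of $\mathsf H$ is $\cB(o,o)$.
\end{lemma}

\begin{proof}
For $p=p'=o$ we have $D_\varpi=\varpi$, $D_{\varpi^{-1}}=\varpi^{-1}z_1$, and
\[
\pm D_{r_i}=\partial_i\,(\kappa-z_i+z_{i+1})=-(1+\sigma_i).
\]
So the image lies in $\cB(o,o)$. The group $W$ acts simply transitively on the regions of $\R^n$ cut out by $\theta_i\in\Z$ and $\theta_i-\theta_j\in\Z$. The neighbours of the region of $o$ are those of $r_io$ and $\varpi^{\pm1}o$. A minimal gallery of regions lifts, for small $\zeta$, to a minimal gallery of chambers. With these galleries, every $D_g$ is up to sign a product of the elements just listed. Lemma~\ref{lem:basis} gives the other inclusion.
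\end{proof}

\subsection{The module $\mathsf N_\gamma$}

Let $\sv\in V_\lambda$ be the Young seminormal vector of our numbering of the cells. Then $z_i\sv=\kappa c_i\sv$, and $\sigma_i\sv=\sv$ whenever cells $i$ and $i+1$ share a row.

Put $\eta_i=\zeta c_i-\theta_i$. Let $\cK$ be the cone on which $\eta_1>0$ and $\eta$ increases strictly along rows and up columns. Its walls are barriers. Call a root or barrier $\beta$ \emph{special} if it vanishes on the line $\eta=0$; equivalently, $\bar\beta\sv=0$. Up to sign, the special functions are $\eta_i$ with $c_i=0$ and $\eta_i-\eta_j$ with $|c_i-c_j|\le1$. Cells on equal or adjacent diagonals are comparable in the diagram, so no special function vanishes anywhere in $\cK$.

Let $p_0$ be the chamber of $(\theta^-,m)$, where $\theta^-_i=mc_i-\delta_i$. Both $o$ and $p_0$ lie in $\cK$. As $m$ is irrational, only special hyperplanes pass through $(m\mathbf c,m)$, and so $p_0$ coincides with $\cK$ near that point. Hence every chamber outside $\cK$ is reached from $p_0$ by a minimal gallery whose first step crosses a wall of $\cK$. We always choose such galleries.

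For $D\in\cB(o,p_0)$, the product $D\phi(p_0,o)$ lies in $\mathsf H$. We define
\[
\langle D\rangle=\bigl(D\phi(p_0,o)\bigr)\sv\in\mathsf M .
\]
This map is $\mathsf H$-linear, and $\langle Dz_i\rangle=\kappa c_i\langle D\rangle$. Let $\mathsf N_\gamma$ be its image in $\mathsf M_\gamma$.

\begin{lemma}\label{lem:vanish}
Let $p_1$ be adjacent to $p_0$ across a wall of $\cK$. Then $\langle D\phi(p_1,p_0)\rangle=0$ for every $D\in\cB(o,p_1)$.
\end{lemma}

\begin{proof}
The barrier $\theta_1$, and the barriers coming from vertically adjacent cells, are negative on $\cK$. For these walls $\phi(p_1,p_0)$ is special and kills $\sv$.

Otherwise the wall is $\zeta+\theta_i-\theta_{i+1}$, where cells $i,i+1$ share a row, and $\phi(p_1,p_0)=1$. This wall is the only special hyperplane between $o$ and $r_io$. So no special hyperplane separates $p_1$ from $r_io$. Also $\phi(r_io,o)=\kappa-z_i+z_{i+1}$ acts on $\sv$ by $2\kappa$. Thus $f=\phi(p_1,r_io)\phi(r_io,o)$ acts on $\sv$ by a nonzero element of $R$. We have a factorization in $\mathsf H$,
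\[
Df=\bigl(D\phi(p_1,r_io)\,r_i\bigr)\cdot\bigl(r_i\,\phi(r_io,o)\bigr).
\]
The second factor equals $(z_i-z_{i+1})\sigma_i+\kappa$, which kills $\sv$. Hence $\langle Df\rangle=0$. Since $\mathsf M$ is free over $R$, it follows that $\langle D\rangle=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}(1)]
We have $\langle\phi(o,p_0)\rangle=\prod\bar\beta\,\sv$, where $\beta$ runs over the barriers separating $o$ from $p_0$. None of these is special. The closures of $o$ and $p_0$ contain the points $\zeta=0$ and $\zeta=m$ of the line $\eta=0$. So each $\beta$ vanishes on that line at a single rational value $\zeta_0\in[0,m]$, and $\bar\beta$ acts on $\sv$ by a nonzero multiple of $\kappa-\zeta_0\hbar$. By the hypothesis on $\gamma$, this remains nonzero when $\kappa=-\gamma\hbar$. Hence $\hbar^a\sv\in\mathsf N_\gamma$ for some $a$, and $\sv$ generates $\mathsf M_\gamma$.
\end{proof}

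\begin{proof}[Proof of Theorem~\ref{thm:lattice}(2)]
Fix a partition $\nu$ of $n$, and let $\mathsf e\in\mathsf H$ be the averaging idempotent of the Young subgroup $\fS_\nu$. The coefficient of $x^\nu$ in a Frobenius series is the graded dimension of the image of $\mathsf e$. We will find a basis of $\mathsf e\,\mathsf N_\gamma$.

Identify an entry $(\pi,a)$, where $a\le n$, with the real number $\pi+a/(n+1)$. Fix a small $\zeta>0$. The points $(-T,\zeta)$, for fillings with $x^T=x^\nu$, form one $W$-orbit and lie on no barrier. Such a point belongs to $\cK$ exactly when $T\in\Tab(\lambda)$. Let $T^0$ be the filling in this orbit with all levels zero and $T^0_1\le\dots\le T^0_n$. Let $o_\nu$ be the chamber next to $(-T^0,\zeta)$ on which $\theta_1>\dots>\theta_n$. Then
\[
\phi(o,o_\nu)=1,\qquad \phi(o_\nu,o)=\prod(\kappa-z_i+z_j),
\]
the product being over $i<j$ in the same block of $\nu$.

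Let $\partial_\nu\in\cB(o_\nu,o_\nu)$ be the divided difference of the longest element of $\fS_\nu$. The usual formula for the symmetrizer in a degenerate affine Hecke algebra reads $\mathsf e=\pm\partial_\nu\phi(o_\nu,o)/|\fS_\nu|$. Moreover $\mathsf e\,\partial_\nu=\partial_\nu$ and $\cB(o_\nu,p_0)\subseteq\cB(o,p_0)$. Therefore
\[
\mathsf e\,\cB(o,p_0)=\partial_\nu\,\cB(o_\nu,p_0).
\]
Apply Lemma~\ref{lem:basis} to $\cB(o_\nu,p_0)$. For a filling $T$, let $g_T^{-1}o_\nu$ be the chamber next to $(-T,\zeta)$ that is closest to $p_0$. Choose the galleries to the other chambers next to this point so that they pass through it. Then $D_{wg_T}=\pm\partial_wD_{g_T}$ for $w\in\fS_\nu$, and $\partial_\nu\partial_w=0$ unless $w=1$. Hence $\mathsf e\,\mathsf N_\gamma$ is spanned over $\C[\hbar]$ by the vectors
\[
\sv_T=\langle\partial_\nu D_{g_T}\rangle .
\]
By Lemma~\ref{lem:vanish}, $\sv_T=0$ unless $T\in\Tab(\lambda)$.

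The vector $\sv_T$ has degree $|T|$. By part (1), the rank of $\mathsf e\,\mathsf N_\gamma$ in degree $N$ is the coefficient of $q^Nx^\nu$ in $s_\lambda[X/(1-q)]$. This is the number of tableaux with $|T|=N$ and $x^T=x^\nu$. So these $\sv_T$ form a basis.

It remains to find the power of $L$ in the weight of $\partial_\nu D_{g_T}$. There is one divided difference for each root that is positive on $p_0$ and nonpositive at $-T$. These correspond to triples $(i,j,k)$ with $k+\theta^-_i-\theta^-_j>0$ and $T_i\ge T_j+k$. There is one linear factor for each such triple with $k+\theta^-_i-\theta^-_j>m$, and one for each pair $(i,k)$ with $k+\theta_i^-<0$ and $\pi_i<k$. The exponent of $L$ is therefore $d_{\theta^-}(T)$.

Each $d_j^-$ is constant on $\Tab(\lambda)$. Hence $\sv_T$ has weight $q^{|T|}L^{-\inv_m(T)}$, times a power of $L$ that is independent of $T$ and $\nu$.
\end{proof}

\subsection{The centre of mass}

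Setting $\kappa=\hbar=0$ defines a homomorphism $\cP'\rtimes W\to\C(z)\rtimes W$, which we call \emph{reduction}. Translations act trivially on $\C(z)$. By \eqref{eq:lead}, the reductions of the $D_g$ form a basis over $\C(z)$. So the image of $\cB(p',p)$ is free over $\C[z]$, and the kernel of reduction on $\cB(p',p)$ is $(\kappa,\hbar)\cB(p',p)$.

Let $\st_i\in W$ subtract $1$ from $\theta_i$. By \eqref{eq:embed}, the element $\sy_1+\dots+\sy_n$ reduces to $Z=\sum_iz_i\st_i$, which is central in $\C(z)\rtimes W$.

\begin{lemma}\label{lem:Z}
For every chamber $p$, the element $Z$ is the reduction of an element of $\cB(p,p)$.
\end{lemma}

\begin{proof}
We must show that the coordinates of $Z$ in the reduced basis have no poles. The element $\phi(p,\st_ip)\st_i\in\cB(p,p)$ reduces to $z_i\prod_{j\ne i}(z_i-z_j)\,\st_i$. So poles can occur only along the hyperplanes $z_i=z_j$, and by symmetry we consider $z_1=z_2$. We have
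\[
Z=z_2(\st_1+\st_2)+(z_1-z_2)\st_1+\sum_{i>2}z_i\st_i,
\]
and only the first term could produce such a pole.

Let $\alpha=\theta_1-\theta_2+k$ satisfy $0<\alpha(p)<1$, and put $\alpha'=1-\alpha$. Choose integers $a,b$ so that the barriers $\beta=\zeta+\alpha-a$ and $\beta'=\zeta+\alpha'-b$ take values in $(0,1)$ at $p$. Then $|a-b|\le1$. The element $g=r_\alpha\st_1=r_{\alpha'}\st_2$ exchanges $\alpha$ and $\alpha'$. Consider
\[
D=\frac{\bar\beta}{\bar\alpha}(\st_1-g)+\frac{\bar\beta'}{\bar\alpha'}(\st_2-g)+2g\ \in\ \mathcal N,
\]
which reduces to $\st_1+\st_2$.

We check the divisibility conditions for $\cB(p,p)$ that come from barriers involving $\theta_1-\theta_2$. The required factors for $\st_1$ and $\st_2$ are $\bar\beta$ and $\bar\beta'$, and these are present. The required factor for $g$ is $1$ if $a=b$, is $\bar\beta$ if $a=b+1$, and is $\bar\beta'$ if $b=a+1$. If $a=b+1$, then $\beta'-2\alpha'=\beta$, so the coefficient of $g$ is $-\bar\beta/\bar\alpha-\bar\beta/\bar\alpha'$, as required. The case $b=a+1$ is symmetric.

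Thus $fD\in\cB(p,p)$ for a product $f$ of other barriers. The reduction of $f$ is coprime to $z_1-z_2$, so there is no pole along $z_1=z_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}(3)]
Lift $Z$ to an element $Z_0=\sum_gD_gf_g$ of $\cB(p_0,p_0)$ of degree $-1$. For each $g$ that occurs, $\sum_i\eta_i$ takes the value $\sum_i\delta_i-1<0$ at $g^{-1}(\theta^-,m)$. So $g^{-1}p_0$ lies outside $\cK$. By Lemma~\ref{lem:vanish}, $\langle DZ_0\rangle=0$ for all $D\in\cB(o,p_0)$.

Since $Z$ is central, $(\sy_1+\dots+\sy_n)D-DZ_0$ reduces to zero, and hence lies in $(\kappa,\hbar)\cB(o,p_0)$. Applying $\langle\,\cdot\,\rangle$ and setting $\kappa=-\gamma\hbar$ gives the claim.
\end{proof}

\section{Conclusion and further questions}\label{sec:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
The series $C^m_\lambda$ has constant term $s_\lambda$. It is symmetric by Theorem~\ref{thm:sym}, and it satisfies \eqref{A1} and \eqref{A2} by Theorem~\ref{thm:A}. Proposition~\ref{prop:axioms} applies.
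\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:filtration} and Corollary~\ref{cor:pos}]
By Theorem~\ref{thm:lattice}(1), $\mathsf N_\gamma/(\hbar-1)\mathsf N_\gamma=M_\gamma(\lambda)$. The exponent of $L$ defines a filtration of $M_\gamma(\lambda)$ with Rees module $\mathsf N_\gamma$. It is good because $\mathsf H$ is Noetherian and $\mathsf N_\gamma\subseteq\mathsf M_\gamma$. After a shift, its character is $C^m_\lambda=S^m_\lambda$, by Theorem~\ref{thm:lattice}(2) and Theorem~\ref{thm:formula}.

By Theorem~\ref{thm:lattice}(3), the operators $\sx_+=\sum\sx_i$ and $\sy_+=(n\hbar)^{-1}\sum\sy_i$ act on $\mathsf N_\gamma$. They commute with $\fS_n$ and satisfy $[\sy_+,\sx_+]=1$. Moreover $\sy_+$ lowers the degree, so it is locally nilpotent. Hence $\mathsf N_\gamma=\C[\sx_+]\otimes\ker\sy_+$. The second factor is the Rees module of $\overline M_\gamma(\lambda)$, and $\sx_+$ has weight $q$. So the character of $\overline M_\gamma(\lambda)$ is $(1-q)S^m_\lambda$. Its Schur coefficients are graded multiplicities, which proves the corollary.
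\end{proof}

\begin{question}
Suppose that $\gamma$ is rational and $m$ is close to $|\gamma|$. Which morphisms between standard modules are strict for these filtrations, and what are the characters of the filtered simple quotients? An answer would address the remaining part of the picture in \cite{GN}.
\end{question}

\begin{question}
In \cite{HHL,AMM} the cancellations come from sign-reversing bijections. Is there such a proof of Theorem~\ref{thm:cancel}?
\end{question}

\end{document}
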